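\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\dr}{\mathrm d}
\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathcal C}
\newcommand{\K}{\mathbf K}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{A note on Ornstein--Zernike decay under $\delta$-pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every non-constant even convex interaction $V:\R\to\R$, every pinning
strength and every dimension $d\ge2$, we find the exact asymptotics of the
two-point function of the $\delta$-pinned $\nabla\phi$ interface. It is of
Ornstein--Zernike form, with a mass and an amplitude which are analytic in the
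direction.
\end{abstract}
\maketitle

The subject of this note is the two-point function of pinned gradient
interfaces over $\Z^d$, $d\ge2$. The energy of a configuration is formally
\[
\mathcal H(\phi)=\sum_{x\sim y}V(\phi_x-\phi_y),
\]
with one term for each nearest neighbour edge. We ask only two things of the
interaction:
\begin{itemize}
\item $V:\R\to\R$ is even and convex;
\item $V$ is not constant.
\end{itemize}

\begin{rem}
We normalize $V(0)=0$ and write $V'$ for the right derivative. Such a $V$ grows
at least linearly. It need not be smooth or strictly convex, and it may grow
arbitrarily fast: $|a|$, $a^4$, $\e^{a^2}-1$ and $(|a|-1)_+$ are all allowed.
The positive constants $c,C$ may change from line to line. They depend on
$d$, $V$, the pinning strength and previously fixed parameters, but never on
the volume or on the boundary data.
\end{rem}

For a finite $\Lambda\subset\Z^d$ and $J\in\R$, the $\delta$-pinned measure is
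\[
\hat\P_\Lambda(\dr\phi)=\frac1{\hat Z_\Lambda}\,\e^{-\mathcal H(\phi)}
\prod_{x\in\Lambda}\big(\dr\phi_x+\e^J\delta_0(\dr\phi_x)\big)
\prod_{x\notin\Lambda}\delta_0(\dr\phi_x).
\]
That a weak attraction to height zero localizes the two-dimensional interface
was shown in \cite{DMRR} for quadratic $V$, and in \cite{DV} for $V''\ge c$.
Exponential decay of the covariance was obtained in \cite{BB} for quadratic $V$.
Ioffe and Velenik \cite{IV} proved it for $c\le V''\le C$, and expected the
upper bound on $V''$ to be unnecessary. The sharpest published results we know
of are those of Bolthausen and Velenik \cite{BV}. For quadratic $V$ they
construct the infinite volume state, show that the rate of decay exists, and
find its order as $J\to-\infty$. For other $V$ they leave open even the
existence of the thermodynamic limit.

These works describe the decay on the exponential scale. Exact asymptotics
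outside perturbative regimes are known for self-avoiding walks \cite{CC},
percolation \cite{CI,FH}, Ising and random cluster models \cite{CIV1,CIV2,DM},
and annealed walks among independent traps \cite{IV2}. We are not aware of such
a result for the pinned gradient interface, even for quadratic $V$. Below,
$|x|$ is the Euclidean norm.

\begin{thm}\label{OZ}
Let $d\ge2$ and $J\in\R$. As $\Lambda\nearrow\Z^d$, the measures
$\hat\P_\Lambda$ converge weakly to a translation invariant measure $\hat\P$.
There are a norm $\xi$ on $\R^d$ and a function
$\Psi:\mathbb S^{d-1}\to(0,\infty)$ such that
\begin{equation}\label{oz}
\Cov_{\hat\P}(\phi_0;\phi_x)=\frac{\Psi(x/|x|)}{|x|^{(d-1)/2}}\,
\e^{-\xi(x)}\,\big(1+o(1)\big)
\end{equation}
uniformly as $|x|\to\infty$. Both $\xi$ and $\Psi$ are real analytic on
$\mathbb S^{d-1}$, and the surface $\{\xi=1\}$ has positive curvature.

There is also $c_0<\infty$ such that \eqref{oz} holds for $\hat\P_\Lambda$,
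uniformly in the finite sets $\Lambda\supset\{y:|y|\le c_0|x|\}$. Finally, for
all finite $\Lambda$ and all $x,y$,
\begin{equation}\label{rough}
0\le\Cov_{\hat\P_\Lambda}(\phi_x;\phi_y)\le C\e^{-c|x-y|}.
\end{equation}
\end{thm}

\begin{rem}
The bound \eqref{rough} is the estimate of \cite{IV}, with no condition on
$V''$. Here it is a by-product of the proof of \eqref{oz}.

The restriction $d\ge2$ is necessary. For $d=1$ and quadratic $V$ the zeros of
$\phi$ form a renewal process with gap law proportional to $n^{-1/2}\e^{-mn}$,
for some $m>0$, and the field is a Gaussian bridge in each gap. Summing over
the gaps which contain $0$ and $x$ gives a covariance of order
$|x|^{-3/2}\e^{-m|x|}$.

We do not treat non-convex interactions, or those taking the value $+\infty$.
\end{rem}

In place of the random walk representation used in \cite{IV}, we work with the
sign clusters of the field. This representation goes back to the cluster
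algorithms of Swendsen--Wang, Wolff and Evertz et al.; see \cite{CP} for its
history and for applications to random surfaces. We need a class of measures
which is stable under the removal of a cluster.

A \emph{model} $\m=(\Lambda,h)$ consists of a finite set $\Lambda$ and a number
$h_e\ge0$ for each \emph{boundary edge} $e$, that is, each edge with exactly
one end in $\Lambda$. An edge $xy$ inside $\Lambda$ has weight
$\e^{-V(\phi_x-\phi_y)}$. A boundary edge $e$ with end $x\in\Lambda$ has weight
$\e^{-U_e(|\phi_x|)}$, where
\[
U_e(a)=V(a+h_e)-V(h_e),\qquad a\ge0 .
\]
The function $U_e$ is convex, $U_e(0)=0$, and $U_e-V$ is nondecreasing.
Integrating the product of the weights against
$\prod_{x\in\Lambda}(\dr\phi_x+\e^J\delta_0(\dr\phi_x))$ defines a partition
function $Z(\m)$ and a measure $\P_\m$. We put $\phi=0$ off $\Lambda$, so that
$\P_{(\Lambda,0)}=\hat\P_\Lambda$. A site of $\Lambda$ is \emph{dry} if $\phi$
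vanishes there. The model $\m\setminus S$ is obtained by deleting the set $S$
and putting $h=0$ on the new boundary edges. Its measure is $\P_\m$ conditioned
on $S$ being dry.

Given $\phi$, declare each edge $xy$ with $\phi_x\phi_y>0$ \emph{open},
independently, with probability
\begin{equation}\label{open}
1-\exp\{V(\phi_x-\phi_y)-V(\phi_x+\phi_y)\}.
\end{equation}
All other edges are closed. By convexity, \eqref{open} is nondecreasing in
$|\phi_x|$ and $|\phi_y|$. In the joint law a closed edge inside $\Lambda$ has
weight $\e^{-V(|\phi_x|+|\phi_y|)}$, whatever the signs. Hence reversing the
sign of $\phi$ on an open cluster preserves the joint law. Let $\CC_o$ be the
set of sites in the open cluster of $o\in\Lambda$, with $\CC_o=\emptyset$ if
$o$ is dry.

An \emph{animal} $\gamma=(S,\omega,\psi)$ consists of a finite set
$S\subset\Z^d$, a set $\omega$ of open edges inside $S$, and heights
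$\psi:\Z^d\to[0,\infty)$ with support $S$. It is \emph{connected} if the graph
$(S,\omega)$ is. The symbol $\dr\gamma$ means summation over $(S,\omega)$ and
Lebesgue integration over the heights. For an edge $e=xy$ of $\Z^d$ set
\[
\begin{array}{lll}
w_e(\gamma)=\e^{-V(\psi_x-\psi_y)}-\e^{-V(\psi_x+\psi_y)},\quad&
\Delta_e=|\psi_x-\psi_y|\quad&\text{if }e\in\omega,\\[2pt]
w_e(\gamma)=\e^{-V(\psi_x+\psi_y)},&\Delta_e=\psi_x+\psi_y&\text{otherwise.}
\end{array}
\]
If $S\subset\Lambda$, let $\m^\gamma$ be obtained from $\m$ by deleting $S$ and
giving each new boundary edge $xy$, $x\in S$, the value $h_{xy}=\psi_x$. Define
\begin{equation}\label{wm}
w_\m(\gamma)=\frac{Z(\m^\gamma)}{Z(\m)}\prod_{e\subset\Lambda}w_e(\gamma)
\prod_{\substack{e=xy\\ x\in\Lambda,\ y\notin\Lambda}}\e^{-U_e(\psi_x)} .
\end{equation}
Let $\Gamma_o$ be the animal formed by $\CC_o$, its open edges and the heights
$|\phi|$. Collecting the edge weights gives three facts.
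\begin{itemize}
\item On the connected animals containing $o$, the law of $\Gamma_o$ is
$2w_\m(\gamma)\dr\gamma$.
\item Given such a value $\Gamma_o=\gamma$, the configuration in
$\Lambda\setminus S$ has law $\P_{\m^\gamma}$.
\item For disjoint animals,
$w_\m(\gamma\cup\gamma')=w_\m(\gamma)\,w_{\m^\gamma}(\gamma')$. Here the edges
between $\gamma$ and $\gamma'$ are closed.
\end{itemize}

The proof of Theorem~\ref{OZ} runs as follows. Suppose that clusters are small
in all models at once. Then the logarithm of the first factor in \eqref{wm} is
an exponentially decaying interaction, which becomes exactly local once each
site is given a random range. The weight of a cluster then factorizes at
certain edges, and the covariance satisfies a renewal equation. It remains to
show that long clusters have many such edges. For this we cut a cluster along
$k$ hyperplanes. The cost is $C^k$, and for a cluster with few bottlenecks it
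is outweighed by the number of ways to choose the hyperplanes.

To say what ``small'' means, define the \emph{load} of a site $x\in S$, and of
the whole animal, by
\[
\mu_x=1+\log^+(1/\psi_x)+\sum_{e\ni x}\Delta_e,\qquad
\|\gamma\|=\sum_{x\in S}\mu_x .
\]
Both $|S|$ and $\max\psi$ are at most $\|\gamma\|$.

\begin{thm}\label{Key}
There are $\delta,c>0$ and $C<\infty$, depending only on $d,V,J$, such that for
every model $\m=(\Lambda,h)$ and every $o\in\Lambda$,
\[
\E_\m\,\e^{\delta\|\Gamma_o\|}\le C\qquad\text{and}\qquad
\P_\m(\phi_o=0)\ge c .
\]
\end{thm}

Theorem~\ref{Key} is proved in the last part of the note. We first deduce
Theorem~\ref{OZ} from it.

\vskip 0.2in
\noindent{\it Proof of Theorem~\ref{OZ}:}\ \
Since $V$ is convex, the density of $\P_\m$ with respect to the product
reference measure satisfies the FKG lattice condition. Hence \cite{Pr}
nondecreasing functions of $\phi$ are positively correlated, and the law of
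the field given $\phi_y=a$ increases stochastically with $a$. Say that $g$
\emph{controls} $f$ if $g+f$ and $g-f$ are both nondecreasing. As observed by
Newman \cite{N}, if $g_i$ controls $f_i$, then expanding the four nonnegative
covariances $\Cov(g_1\pm f_1;g_2\pm f_2)$ gives
\begin{equation}\label{newman}
|\Cov_\m(f_1;f_2)|\le\Cov_\m(g_1;g_2).
\end{equation}
If $g_1,g_2$ are odd nondecreasing functions on $\R$ with $|g_i(a)|\le1+|a|$,
then sign reversal and Theorem~\ref{Key} give
\begin{equation}\label{odd}
0\le\Cov_\m\big(g_1(\phi_x);g_2(\phi_y)\big)
=\E_\m\big[g_1(\phi_x)g_2(\phi_y);\,y\in\CC_x\big]\le C\e^{-c|x-y|}.
\end{equation}
This contains \eqref{rough}.

Let $f$ be a bounded Lipschitz function of finitely many heights. It is
controlled by a multiple of their sum, and $\one_{\{\phi_x=0\}}$ is controlled
by $\operatorname{sgn}\phi_x$. Deleting $x$ from $\Lambda$ changes
$\hat\E_\Lambda f$ by
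$\Cov_{\hat\P_\Lambda}(f;\one_{\{\phi_x=0\}})/\hat\P_\Lambda(\phi_x=0)$, which
is therefore at most $C_f\e^{-c|x|}$ in absolute value. So $\hat\E_\Lambda f$
has a limit which does not depend on how $\Lambda$ exhausts $\Z^d$.
Theorem~\ref{Key} gives tightness and uniform integrability. Thus $\hat\P$
exists, it is translation invariant, and the covariances converge.

For $\m=(\Lambda,0)$ put $F_\Lambda(\psi)=\log(Z(\m^\gamma)/Z(\m))$. This
depends on $\gamma$ only through $\psi$.

\begin{prop}\label{local}
The limit $F=\lim_{\Lambda\nearrow\Z^d}F_\Lambda$ exists. If
$\psi,\psi',\psi''$ have disjoint finite supports $S,S',S''$, and
$S\subset\Lambda$, then
\begin{gather}
|F(\psi)-F_\Lambda(\psi)|\le C\sum_{x\in S,\ y\notin\Lambda}\e^{-c|x-y|},
\label{F0}\\
|F(\psi+\psi')-F(\psi)|\le C|S'|,\label{F1}\\
|F(\psi+\psi'+\psi'')-F(\psi+\psi')-F(\psi+\psi'')+F(\psi)|
\le C\!\!\sum_{x\in S',\,y\in S''}\!\!\e^{-c|x-y|}.\label{F2}
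\end{gather}
\end{prop}

\noindent{\it Proof:}\ \
To \emph{freeze} a site $x$ of a model $\m$ at height $a\ge0$ means to delete
it and to give the value $a$ to the new boundary edges. This multiplies $Z(\m)$
by $\e^{-J}\E_\m f_x$, where
\[
f_x=\one_{\{\phi_x=0\}}\prod_{y\sim x}
\exp\{V(a)+V(\phi_y)-V(a+|\phi_y|)\}.
\]
Freezing two sites $x,x'$, possibly at different heights, multiplies it by
$\e^{-2J}\E_\m f_xf_{x'}$. We have $0\le f_x\le1$, and $f_x=1$ when $\phi$
vanishes at $x$ and its neighbours. By repeated use of the second bound in
Theorem~\ref{Key}, these expectations all lie in $[c,1]$.

Each factor of $f_x$ has the form $\varphi(\phi_y)$, with $\varphi$ even,
nonnegative, nonincreasing on $[0,\infty)$ and $\varphi(0)=1$. Hence $f_x$ is
controlled by the sum of the $2d+1$ odd nondecreasing functions
$\operatorname{sgn}(\phi_y)(1-\varphi(\phi_y))$. By \eqref{newman} and
\eqref{odd},
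\[
\Big|\log\frac{\E_\m f_xf_{x'}}{\E_\m f_x\,\E_\m f_{x'}}\Big|\le C\e^{-c|x-x'|}.
\]
So freezing $x$ changes $\log Z$ by a bounded amount, and this amount varies by
at most $C\e^{-c|x-x'|}$ if $x'$ has been frozen beforehand. Freezing sites one
at a time gives \eqref{F1} and \eqref{F2} for $F_\Lambda$. Shrinking $\Lambda$
is the same as freezing sites at height $0$, which gives the existence of the
limit and \eqref{F0}.\qed

\vskip 0.1in
The function $F$ is invariant under translations and the other lattice
symmetries, and $F(0)=0$. Define the infinite volume weight
\[
w(\gamma)=\e^{F(\psi)}\prod_ew_e(\gamma).
\]
By the factorization of $w_\m$, Theorem~\ref{Key} and Fatou's lemma, for every
animal $\gamma$, possibly empty, and every site $y$,
\begin{equation}\label{spare}
\int\e^{\delta\|\gamma'\|}\,w(\gamma\cup\gamma')\,\dr\gamma'\le Cw(\gamma),
\end{equation}
where $\gamma'$ runs over the connected animals which contain $y$ and are
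disjoint from $\gamma$. By \eqref{odd}, \eqref{F0} and the uniform tail bounds,
\[
G(x):=\Cov_{\hat\P}(\phi_0;\phi_x)=2\int\psi_0\psi_x\,w(\gamma)\,\dr\gamma ,
\]
where $\gamma$ runs over the connected animals containing $0$ and $x$. Let
$\tau(x)$ be the integral of $w$ alone over the same animals.

If $\Lambda\supset\{|y|\le c_0|x|\}$, the animals with $|S|\ge c_0|x|/2$
contribute at most $C\e^{-\delta c_0|x|/4}$ to $G(x)$ and to its finite volume
version. On the other animals $w_{(\Lambda,0)}/w\to1$ uniformly as
$|x|\to\infty$, by \eqref{F0}. So the finite volume form of \eqref{oz} follows
from \eqref{oz} once $c_0$ is large.

Fix $b\ge1$ with $V(b)>0$ and put $I=[b,b+1]$. Since $V$ is strictly increasing
on $[b,\infty)$, the weight of an open edge is a positive continuous function
of its two heights on $(0,\infty)\times I$. Let $2\eta$ be its minimum on
$I\times I$. Write $\hat f(t)=\sum_x\e^{t\cdot x}f(x)$, and let $\K$ be the
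closure of the convex set $\{t\in\R^d:\hat\tau(t)<\infty\}$. It is symmetric,
and it contains a neighbourhood of $0$ by \eqref{spare}. It is bounded, because
straight open segments with heights in $I$ give $\tau(n\be_j)\ge c^{n+1}$.

Fix $t\in\partial\K$. By symmetry we may assume that $t_1=\max_j|t_j|$. The
\emph{level} $\ell(x)=t\cdot x/t_1$ changes by at most $1$ along an edge, and
$\ell(\be_1)=1$. Since $\hat\tau(\lambda t)<\infty$ for all $\lambda\in(0,1)$,
\begin{equation}\label{Tn}
T_n:=\sum_{|x|\le n}\e^{t\cdot x}\tau(x)=\e^{o(n)} .
\end{equation}

\vskip 0.1in
We now make the weight local. Obtaining exact renewals from additional
randomness is a known device; compare \cite{IST,OV}. Choose $\beta>0$ such that
the sum of $\e^{-c|y|}$ over the sites at graph distance at least $r$ from $0$
is at most $C\e^{-\beta r}$, with $c$ as in \eqref{F2}. For $x\in S$ and an
integer $r\ge0$, let $\psi^{x,r}$ be the restriction of $\psi$ to the sites
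which are lexicographically later than $x$ and within graph distance $r$ of it.
Put
\[
F_{x,r}=F(\psi^{x,r}+\psi_x\one_{\{x\}})-F(\psi^{x,r}).
\]
Then $F(\psi)=\sum_{x\in S}F_{x,\infty}$, $|F_{x,r}|\le C$, and
$|F_{x,r}-F_{x,r-1}|\le c_1\e^{-\beta r}$ for some $c_1$. Therefore
\[
E_{x,r}=\exp\Big\{F_{x,r}-c_1\sum_{j>r}\e^{-\beta j}\Big\}
\]
increases with $r$ to $\e^{F_{x,\infty}}$. With $E_{x,-1}=0$, the increment
$q_{x,r}=E_{x,r}-E_{x,r-1}$ is nonnegative and depends only on the heights
within graph distance $r$ of $x$.

A \emph{decoration} of an animal assigns an integer radius $r_x\ge0$ to each
site, and marks some of the open edges whose two heights lie in $I$. A marked
edge $xy$ gets the weight $\eta\e^{-V(\psi_x)-V(\psi_y)}$. If such an edge is
left unmarked, it gets the rest of $w_{xy}(\gamma)$, which is at least $\eta$.
The other edges keep their weights. Let $W$ be the product of all edge weights
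and of $\prod_xq_{x,r_x}$.

Summing $W$ over the decorations of $\gamma$ gives $w(\gamma)$. Under the
probability distribution $W/w(\gamma)$ the radii and the marks are independent,
each eligible edge is marked with probability at least $c$, and
\begin{equation}\label{radii}
\operatorname{Prob}(r_x=0)\ge c,\qquad
\operatorname{Prob}(r_x>r)\le C\e^{-\beta r}.
\end{equation}

A \emph{neck} of a connected animal is an open edge $(v,v+\be_1)$ with both
heights in $I$, such that no third site of the animal has its level in the
interval $[\ell(v),\ell(v)+1]$. The intervals of distinct necks have disjoint
interiors. A neck \emph{lies between $0$ and $x$} if its interval is contained
in $[0,\ell(x)]$.

In a decorated animal the \emph{shadow} of a site $y$ is
$[\ell(y)-r_y,\ell(y)+r_y]$. A \emph{break} is a marked neck whose two ends have
radius $0$ and whose interval meets no other shadow. A site $v$ is a
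\emph{right tip} if $\psi_v\in I$, $r_v=0$ and all other shadows lie in
$(-\infty,\ell(v))$. Left tips are defined symmetrically. A \emph{bridge} is a
connected decorated animal with both tips.

Removing a break leaves two connected decorated animals: $\gamma_-$ with right
tip $v$, and $\gamma_+$ with left tip $v+\be_1$. No other lattice edge joins
them, and no factor $q_{y,r_y}$ of one involves the heights of the other. Hence
\[
W(\gamma)=\eta\,W(\gamma_-)\,W(\gamma_+).
\]
Conversely, any two animals with such tips can be joined by a marked edge. The
breaks of the result are this edge and the breaks of the two parts.

Let $\langle\,\cdot\,\rangle_x$ denote integration against $W$ over the
connected decorated animals which contain $0$ and $x$ and have no break between
$0$ and $x$. Set
\begin{align*}
G_0(x)&=2\langle\psi_0\psi_x\rangle_x,&
L(x+\be_1)&=2\eta\,\langle\psi_0\one_{\{x\text{ right tip}\}}\rangle_x,\\
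R(x)&=\langle\psi_x\one_{\{0\text{ left tip}\}}\rangle_x,&
Q(x+\be_1)&=\eta\,\langle\one_{\{0\text{ left tip},\ x\text{ right tip}\}}\rangle_x .
\end{align*}
Splitting at all the breaks between $0$ and $x$ gives the renewal equation
\begin{equation}\label{renewal}
G=G_0+\sum_{k\ge0}L*Q^{*k}*R .
\end{equation}
The function $\tau$ satisfies the same equation, with the same $Q$, once the
factors $2,\psi_0,\psi_x$ are dropped from $G_0,L,R$.

The bridges from $0$ to $x$ with exactly $j$ breaks have total weight
$\eta^{-1}Q^{*(j+1)}(x+\be_1)$, and the sum of these weights over $j$ is at
most $\tau(x)$. Thus $\hat Q(\lambda t)<1$ for $\lambda\in(0,1)$, and by
Fatou's lemma
\begin{equation}\label{Qle1}
\hat Q(t)\le1 .
\end{equation}

\vskip 0.1in
Our next aim is to show that long clusters have many necks. For $z\in\R$ let
\[
\Theta_\gamma(z)=\sum_{y\in S}\mu_y\,\e^{-\beta|\ell(y)-z|}.
\]
For every $M$ there is $M'$ with the following property:
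\begin{equation}\label{thin}
\parbox{0.8\textwidth}{if $\Theta_\gamma(z)\le M$, then at most $M'$ sites of
$\gamma$ satisfy $|\ell(y)-z|\le1$, and their heights lie in $[1/M',M']$.}
\end{equation}
Only the upper bound on the heights needs an argument. Starting from $y$, take
steps $\be_2$, each followed when necessary by a step $\pm\be_1$. This gives an
infinite self-avoiding path in $\{|\ell-z|\le2\}$. It eventually leaves $S$, so
$\psi_y$ is at most the sum of the loads along it, which is at most
$M\e^{2\beta}$. Here we have used $d\ge2$.

Order the sites by level, breaking ties lexicographically. For a connected
animal $X$, let $u(X)$ and $v(X)$ be its first and last sites, and $N(X)$ its
number of necks. Let $\mathcal X_M$ be the set of connected $X$ with $u(X)=0$,
$\Theta_X(0)\le M$ and $\Theta_X(\ell(v(X)))\le M$.

\begin{prop}\label{cross}
For all $M<\infty$ and $\theta>0$,
\[
\int_{\mathcal X_M}\e^{t\cdot v(X)-\theta N(X)}\,w(X)\,\dr X<\infty .
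\]
\end{prop}

\noindent{\it Proof:}\ \
Write $v=v(X)$. Add the sites $-\be_1$ and $v+\be_1$, with heights in $I$, and
join them by open edges to $0$ and to $v$ respectively. By \eqref{thin} and
\eqref{F1}, the new animal $X'$ satisfies $w(X')\ge c\,w(X)$.

For a site $y$ of $X$ let $d_y=\min\{\ell(y),\ell(v)-\ell(y)\}$. A decoration
makes $X'$ a bridge if the two new radii vanish and $r_y\le d_y$ for all other
$y$. By \eqref{radii} this has probability at least
\[
c\prod_y\max\{c,1-C\e^{-\beta d_y}\}\ge
c\exp\Big\{-C'\sum_y\e^{-\beta d_y}\Big\}\ge c\,\e^{-2C'M}.
\]
The bridge determines $X$ and has at most $N(X)+2$ breaks. So the integral is
at most $C\sum_j\e^{-\theta j}\hat Q(t)^{j+1}$, which is finite by
\eqref{Qle1}.\qed

\vskip 0.1in
Let $\nu$ be the measure $\e^{t\cdot x}w(\gamma)\dr\gamma$ on pairs
$(\gamma,x)$, where $\gamma$ is connected and contains $0$ and $x$. Put
$\Omega_n=\{n-1<\|\gamma\|\le n\}$, so that $\nu(\Omega_n)\le T_n$. The entropy
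argument in the next proof is in the spirit of Kesten's pattern theorem
\cite{K}.

\begin{prop}\label{necks}
There is $\rho>0$ such that the pairs in $\Omega_n$ with fewer than $\rho n$
necks between $0$ and $x$ have $\nu$-measure at most $C\e^{-cn}$.
\end{prop}

\noindent{\it Proof:}\ \
We may take $n$ large. By \eqref{spare}, the pairs in $\Omega_n$ with
$t\cdot x\le\delta n/2$ have measure at most $Cn\e^{-\delta n/2}$. Let
$\Omega_n'$ consist of the remaining pairs with fewer than $\rho n$ necks
between $0$ and $x$. For these, $\ell(x)\ge2c_2n$ with $c_2=\delta/(4t_1)$.
Since $\sum_{z\in\Z}\Theta_\gamma(z)\le Cn$, we can fix $M$ so that at least
$c_2n$ integers $z\in(0,\ell(x))$ satisfy $\Theta_\gamma(z)\le M$. Choose
$z_1<\dots<z_k$ among them, where $1\le k\le c_2n$. There are at least
$(c_2n/k)^k$ choices. The constants below do not depend on $k$, $n$ or $\rho$.

\smallskip
{\it Cutting.} Put $z_0=-\infty$ and $z_{k+1}=\infty$. Let $\gamma_i$ be the
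restriction of $\gamma$ to the slab $\{z_i\le\ell<z_{i+1}\}$. Then
\begin{equation}\label{cut}
w(\gamma)\le C^k\prod_{i=0}^kw(\gamma_i).
\end{equation}
Indeed, by \eqref{F2}, separating $\gamma_{i-1}$ from
$\gamma_i\cup\dots\cup\gamma_k$ changes $F$ by at most $C\Theta_\gamma(z_i)$.
An edge $yy'$ joining two slabs has weight at most $1$ on the left of
\eqref{cut}, and weight $\e^{-V(\psi_y)-V(\psi_{y'})}$ on the right. By
\eqref{thin} the product of the latter weights is at least $c^k$. All other
edges have the same weight on both sides.

Call the open edges joining different slabs \emph{cut edges}, and the connected
components of the $\gamma_i$ \emph{pieces}. Every piece contains an end of a
cut edge. By \eqref{thin} there is a constant $M_1$ which bounds, in each slab,
the number of such ends counted with multiplicity, and hence the number of
pieces.

Let $X_0$ be the piece containing $0$, and $X_k$ the piece containing $x$. For
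$0<i<k$ an open path from $0$ to $x$ crosses slab $i$. So some piece of this
slab meets cut edges at both $z_i$ and $z_{i+1}$; select one, $X_i$, by a fixed
rule. Call all other pieces \emph{spare}, and let $\sigma$ be their total
number of sites. Write $u_i=u(X_i)$ and $v_i=v(X_i)$. For $1\le i\le k$ the
levels of $v_{i-1}$ and $u_i$ are within $1$ of $z_i$, so
\begin{equation}\label{tilt}
t\cdot x\le Ck+t\cdot v_0+\sum_{0<i<k}t\cdot(v_i-u_i)+t\cdot(x-u_k).
\end{equation}

When $X_i$ is regarded as an animal on its own, $\Delta_e$ can increase only at
cut edges, and there by a bounded amount. Hence $X_i-u_i\in\mathcal X_{M_2}$
for $0<i<k$, with a constant $M_2$. A neck of such an $X_i$ is a neck of
$\gamma$ between $0$ and $x$, unless its interval contains the level of a site
of a spare piece. Each site spoils at most two necks in this way. Thus
\begin{equation}\label{few}
\sum_{0<i<k}N(X_i)\le\rho n+2\sigma .
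\end{equation}

\smallskip
{\it Encoding.} Number, by a fixed rule, the cut edges at each $z_i$ and the
pieces in each slab, starting with $X_i$. The \emph{diagram} records, for each
cut edge, its direction and the numbers of the two pieces it joins. For each
end which lies in some $X_i$, it also records the rank of that site in $X_i$,
counted from the side where the edge is attached. These ranks are bounded by
\eqref{thin}, so there are at most $C^k$ diagrams.

The \emph{root} of a spare piece is its end of the first cut edge attached to
it. List the vectors $y_1,y_2,\dots$ which lead, in each spare piece, from the
root to the other ends of cut edges. There are at most $Ck$ of them, and
\begin{equation}\label{vectors}
\sum_j|y_j|\le M_1\sigma .
\end{equation}

Suppose that we know the diagram, the vectors $y_j$, the animal $X_0$ and the
translates $X_i-u_i$, $1\le i\le k$. Each cut edge then fixes the relative
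position of the two pieces it joins. Since $\gamma$ is connected, this
determines the positions of all $X_i$, of all roots and of all cut edges. It
also determines the integers $z_i$, because an edge crosses at most one integer
level. If we know in addition $x-u_k$ and the spare pieces, we recover
$(\gamma,x,z_1,\dots,z_k)$. The encoding only relabels the heights, so it
preserves Lebesgue measure.

\smallskip
{\it Summation.} Take $\theta=\delta/3$. By \eqref{few} and \eqref{vectors},
\[
\theta\Big(\rho n+3\sigma-\sum_{0<i<k}N(X_i)-\frac1{M_1}\sum_j|y_j|\Big)\ge0 .
\]
Together with \eqref{cut} and \eqref{tilt} this gives
\begin{multline*}
\e^{t\cdot x}w(\gamma)\le C^k\e^{\theta\rho n}\;
\e^{t\cdot v_0}\,\e^{t\cdot(x-u_k)}
\prod_{0<i<k}\e^{t\cdot(v_i-u_i)-\theta N(X_i)}\\
\times\prod_j\e^{-\theta|y_j|/M_1}\times\e^{\delta\sigma}\prod_{i=0}^kw(\gamma_i).
\end{multline*}
We integrate the right side over the encoding data, beginning with the spare
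pieces. Their roots are fixed by the other data. Applying \eqref{spare} to them
one at a time replaces $\e^{\delta\sigma}\prod_iw(\gamma_i)$ by
$C^k\prod_iw(X_i)$. Next, each $X_i$ with $0<i<k$ contributes a constant, by
Proposition~\ref{cross}. The animal $X_0$ and the pair $(X_k-u_k,x-u_k)$
contribute at most $T_n$ each. The vectors and the diagram contribute $C^k$.
Altogether, for some constant $c_3$,
\[
(c_2n/k)^k\,\nu(\Omega_n')\le c_3^{\,k}\,\e^{\theta\rho n}\,T_n^2 .
\]
Fix $\epsilon\in(0,c_2)$ with $c_2/\epsilon\ge\e\,c_3$, and take
$k=\lfloor\epsilon n\rfloor$ and $\rho=\epsilon/(2\theta)$. Then
$\nu(\Omega_n')\le\e^{1-\epsilon n/2}T_n^2$, and \eqref{Tn} finishes the
proof.\qed

\begin{prop}\label{gap}
There is $\epsilon>0$ such that
$\sum_x\e^{t\cdot x}\langle\e^{\epsilon\|\gamma\|}\rangle_x<\infty$.
\end{prop}

\noindent{\it Proof:}\ \
Fix $(\gamma,x)\in\Omega_n$ with at least $\rho n$ necks between $0$ and $x$.
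By Proposition~\ref{necks} and \eqref{Tn}, it suffices to show that a random
decoration turns none of them into a break with probability at most
$C\e^{-cn}$.

Let $D$ be an integer, and call a site $y$ \emph{long} if $r_y>D$. The shadows
of the long sites meet at most $Y=\sum_{y\text{ long}}(2r_y+2)$ neck intervals.
By \eqref{radii}, the expectation of $\e^{\beta Y/4}$ is at most
$(1+C\e^{-\beta D/2})^n$. We can therefore fix $D$ so that
$\operatorname{Prob}(Y>\rho n/4)\le\e^{-cn}$.

Say that a site is \emph{near} a neck if its level is within $D$ of the neck's
interval. Each site is near at most $2D+2$ necks. So at most $\rho n/2$ necks
have more than $D'=2(2D+2)/\rho$ near sites.

Condition on the set of long sites and on their radii, and suppose that
$Y\le\rho n/4$. At least $\rho n/4$ of our necks have at most $D'$ near sites
and meet no long shadow. None of their near sites is long. Keeping every
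$(2D+2)$-th of them, we obtain $cn$ necks with disjoint sets of near sites.
Such a neck is a break if it is marked and all its near sites have radius $0$.
These events are conditionally independent, and each has probability at least
$c^{D'+1}$. So they all fail with probability at most $\e^{-cn}$.\qed

\vskip 0.1in
What remains is standard renewal theory, as in \cite{CI}. Since $|x|$, $\psi_0$
and $\psi_x$ are at most $\|\gamma\|$, Proposition~\ref{gap} shows that
$\hat G_0,\hat L,\hat Q,\hat R$ and their analogues for $\tau$ are finite and
analytic in a neighbourhood $\mathcal U$ of $t$. Animals with one site show
that they are positive.

Take heights in $I$, zero radii and no marks. A single site, a single edge in
direction $\be_1$, and the open path with steps
$\be_1,\be_1,\be_j,\be_1,\be_1$ show that $Q$ is positive at $\be_1$, $2\be_1$
and $5\be_1+\be_j$, for $j\ge2$. So the differences of points in the support of
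$Q$ generate $\Z^d$. In particular the Hessian of $\hat Q$ is positive
definite. Also $t\cdot\nabla\hat Q>0$, since $Q$ is supported in
$\{\ell\ge1\}$.

By the renewal equation for $\tau$, a point $t'\in\mathcal U$ satisfies
$\hat\tau(t')<\infty$ if and only if $\hat Q(t')<1$. Hence
\[
\partial\K\cap\mathcal U=\{t'\in\mathcal U:\hat Q(t')=1\}.
\]
As $t\in\partial\K$ was arbitrary, $\partial\K$ is an analytic hypersurface of
positive curvature, and its Gauss map is an analytic diffeomorphism onto
$\mathbb S^{d-1}$. Define $\xi(x)=\max_{t'\in\K}t'\cdot x$. This is a norm, it
is analytic away from $0$, and its unit ball, the polar body of $\K$, has
positively curved boundary.

Let the direction of $x$ lie in a small closed neighbourhood of the outer
normal at $t$. Let $t'\in\partial\K\cap\mathcal U$ be the point with
$t'\cdot x=\xi(x)$. Multiply $L,Q,R$ by $\e^{t'\cdot y}$ and normalize, to
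obtain probability distributions $\tilde L,\tilde Q,\tilde R$. By
\eqref{renewal},
\[
\e^{\xi(x)}G(x)=\hat L(t')\hat R(t')\sum_{k\ge0}
\tilde L*\tilde Q^{*k}*\tilde R\,(x)+O(\e^{-c|x|}).
\]
The mean $\mathbf a=\nabla\hat Q(t')$ of $\tilde Q$ is an outer normal to $\K$
at $t'$, so $x=k_0\mathbf a$ with $k_0=|x|/|\mathbf a|$. Let $\Sigma$ be the
covariance matrix of $\tilde Q$. The lattice local limit theorem
\cite[\S22]{BR} gives
\[
\tilde L*\tilde Q^{*k}*\tilde R\,(x)=
\frac{\exp\{-(k-k_0)^2\,\mathbf a\cdot\Sigma^{-1}\mathbf a/(2k)\}}
{(2\pi k)^{d/2}\sqrt{\det\Sigma}}+O\big(k^{-(d+1)/2}\big).
\]
The error is uniform in $t'$. Indeed, the three distributions have uniformly
exponential tails, and by compactness the characteristic function of $\tilde Q$
has modulus uniformly below $1$ outside any neighbourhood of $0$ in the torus.

By Chernoff's bound the $k$-th term is also at most
$C\exp\{-c(k-k_0)^2/(k+k_0)\}$, so the terms with $|k-k_0|>k_0^{2/3}$ are
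negligible. Summing the others yields \eqref{oz} with
\[
\Psi(x/|x|)=\frac{\hat L(t')\hat R(t')}
{\sqrt{(\mathbf a\cdot\Sigma^{-1}\mathbf a)\det\Sigma}}
\Big(\frac{|\mathbf a|}{2\pi}\Big)^{(d-1)/2},
\]
which is positive and analytic in the direction. Finitely many such
neighbourhoods cover $\mathbb S^{d-1}$. The local expressions for $\Psi$ agree
on overlaps, since they describe the same function $G$. This proves
Theorem~\ref{OZ}.\qed

\vskip 0.2in
\noindent{\it Proof of Theorem~\ref{Key}:}\ \
The idea is to raise all the heights in a cluster by the same small amount.
This leaves its internal gradients unchanged. The resulting identity balances
the force which the cluster exerts on dry sites against the rate at which it
merges with other clusters. Both are proportional to its volume, and merging
has little effect as long as the other clusters are small.

We begin with some consequences of log-concavity. Let $Z^0(\m)$ and $\P^0_\m$
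be the partition function and the measure without the atoms. Then $\P_\m$ is
the mixture of the $\P^0_{\m\setminus A}$, $A\subset\Lambda$, with weights
$\e^{J|A|}Z^0(\m\setminus A)/Z(\m)$.

By Pr\'ekopa's theorem \cite{P}, marginals of log-concave functions are
log-concave. Apply this to the product of the weights of all edges except a
given edge $xy$ meeting $\Lambda$. It follows that under $\P^0_\m$ the density
of $\phi_x-\phi_y$ is $\e^{-V(a)}$ times an even function which is
nonincreasing in $|a|$. So the second moment of $\phi_x-\phi_y$ is at most that
of the density proportional to $\e^{-V}$. Likewise, the density of $\phi_x$ is
largest at $0$, where it equals $Z^0(\m\setminus\{x\})/Z^0(\m)$. If $x$ is at
graph distance $r\ge1$ from $\Lambda^c$, we conclude that
\begin{equation}\label{dist}
\E^0_\m\phi_x^2\le Cr^2,\qquad \E_\m\phi_x^2\le Cr^2,\qquad
\frac{Z^0(\m\setminus\{x\})}{Z^0(\m)}\ge\frac cr .
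\end{equation}
Summing over $A\not\ni x$ shows that under $\P_\m$ the density of $\phi_x$ away
from $0$ is at most $\e^{-J}\P_\m(\phi_x=0)$. Hence
\begin{equation}\label{atom}
\P_\m(|\phi_x|\le a)\le(1+2a\e^{-J})\,\P_\m(\phi_x=0).
\end{equation}
Since $|\phi_o|\le\|\Gamma_o\|$, the second claim of the theorem follows from
the first. Moreover, \eqref{dist}, \eqref{atom} and successive conditioning
give a constant $p>0$ such that, in every model,
\begin{equation}\label{p}
\parbox{0.8\textwidth}{any $j$ given sites of $\Lambda$ adjacent to $\Lambda^c$
are all dry with probability at least $p^j$.}
\end{equation}

Let $\partial S$ be the set of sites of $\Z^d\setminus S$ adjacent to $S$. The
next estimate adapts the arguments of \cite{DV,IV} on regions without dry
sites.

\begin{prop}\label{boundary}
There is $c_4>0$ such that, for all $\m$, $o$ and $n$,
\[
\P_\m\big(|\CC_o|=n,\ |\partial\CC_o|\le c_4n\big)\le C\e^{-cn}.
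\]
\end{prop}

\noindent{\it Proof:}\ \
Let $o\in S\subset\Lambda$ with $|S|=n$ and $|\partial S|=j$. Put
$\m_S=\m\setminus(\Lambda\setminus S)$. From \eqref{wm} and
$Z(\m^\gamma)\le Z(\m\setminus S)$,
\[
\P_\m(\CC_o=S)\le 2Z^0(\m_S)\,Z(\m\setminus S)/Z(\m).
\]
Keeping only the configurations which vanish on $\partial S$, and applying
\eqref{p} to $\m\setminus S$, we get
$Z(\m)\ge p^jZ(\m_S)Z(\m\setminus S)$.

Partition $\Z^d$ into cubes of side $B$. A cube which meets $S$ without lying
in $S$ meets $\partial S$. So $k\ge nB^{-d}-j$ cubes lie in $S$. In the
expansion of $Z(\m_S)$ keep only the sets $A$ consisting of one site from each
of these cubes. Insert these sites in increasing order of the first coordinate
of their cubes. The cube preceding a given one in direction $\be_1$ contains
either a site outside $S$ or a site already inserted. Thus \eqref{dist} applies
at each step with $r\le(d+1)B$, and
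\[
Z(\m_S)\ge\big(c\,\e^JB^{d-1}\big)^kZ^0(\m_S)\ge2^kZ^0(\m_S)
\]
for a large fixed $B$, because $d\ge2$. Consequently
\[
\P_\m(\CC_o=S)\le2\,(2/p)^j\,2^{-nB^{-d}}.
\]
Exploring a connected set $S$ from $o$ encodes it by a word with $n$ ones and
$j$ zeros, so there are at most $\binom{n+j}{j}$ such sets. It remains to sum
over $j\le c_4n$, with $c_4$ small.\qed

\vskip 0.1in
For an edge $e=xy$ with $x\in\CC_o$ and $y\notin\CC_o$ define the \emph{flux}
\[
\Phi_e=\begin{cases}V'(|\phi_x|+|\phi_y|),&y\in\Lambda,\\
V'(|\phi_x|+h_e),&y\notin\Lambda.\end{cases}
\]
Let $\Phi$ be the sum of $\Phi_e$ over those edges for which $y$ is dry or lies
outside $\Lambda$. Below, $\chi:[0,\infty)\to[0,1]$ is a Lipschitz function.
Inside expectations, $\chi$ and $\chi'$ are evaluated at $|\phi_o|$.

\begin{prop}\label{ward}
For all $\m$, $o$ and $s\ge0$,
\begin{multline}\label{identity}
\E_\m\big[\chi\,\Phi\,\e^{s|\CC_o|}\big]=
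\E_\m\big[\chi'\e^{s|\CC_o|};\,\phi_o\ne0\big]
+2\chi(0)\e^{s-J}\P_\m(\phi_o=0)\\
+\E_\m\Big[\chi\,\e^{s|\CC_o|}
\sum_{\substack{x\in\CC_o,\ y\in\Lambda\setminus\CC_o\\ x\sim y}}
\Phi_{xy}\big(\e^{s|\CC_y|}-1\big)\Big].
\end{multline}
In particular $\E_\m\Phi\le2\e^{-J}$.
\end{prop}

\noindent{\it Proof:}\ \
Fix a connected set $S$ with $o\in S\subset\Lambda$. On $\{\CC_o=S\}$ the
vector $\psi=(|\phi_x|)_{x\in S}$ has density $2\kappa(\psi)O(\psi)$. Here
\[
\kappa(\psi)=\sum_{\omega\text{ connecting }S}\ \prod_{e\subset S}w_e(S,\omega,\psi),
\]
and $Z(\m)O(\psi)$ is the integral, over the field in $\Lambda\setminus S$, of
the weights of all remaining edges. In this integral an edge $e=xy$ leaving $S$
has weight $\e^{-V(\psi_x+|\phi_y|)}$ if $y\in\Lambda$, and
$\e^{-U_e(\psi_x)}$ otherwise.

Let $\mathsf D$ be the derivative in the direction $(1,\dots,1)$. Along each
half-line in this direction, $\kappa$ and $O$ are absolutely continuous,
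$\kappa$ is bounded and nondecreasing, and $O$ decreases to $0$. A maximal
half-line in the orthant starts at a point where some height vanishes. If
$|S|\ge2$, then $\kappa=0$ there. If $S=\{o\}$, then $\kappa=1$ and
$O(0)=\e^{-J}\P_\m(\phi_o=0)$. Integration by parts gives
\begin{multline}\label{parts}
-2\int\chi\kappa\,\mathsf DO\,\dr\psi=2\int\chi'\kappa O\,\dr\psi
+2\int\chi O\,\mathsf D\kappa\,\dr\psi\\
+2\chi(0)\e^{-J}\P_\m(\phi_o=0)\one_{\{S=\{o\}\}}.
\end{multline}

The left side equals $\E_\m[\chi\sum_e\Phi_e;\,\CC_o=S]$, where the sum is over
all edges leaving $S$. It is finite. To see this for $e=xy$, bound $\kappa$ by
the product of the factors $\e^{-V(\psi_u-\psi_{u'})}$ over a spanning tree of
$S$, integrate the heights in $S\setminus\{x\}$, and then use
$\int_0^\infty V'(a+a')\e^{-V(a+a')}\dr a=\e^{-V(a')}$.

For an edge $xy\subset S$, the operator $\mathsf D$ annihilates the sum of the
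open and closed weights. It maps the open weight to $2V'(\psi_x+\psi_y)$ times
the closed weight. As in Russo's formula, $\mathsf D\kappa$ is therefore a sum
over the edges $xy\subset S$. Each contributes $2V'(\psi_x+\psi_y)$ times the
weight of the $\omega$ with exactly two components, one containing $x$ and the
other $y$. Two clusters have four choices of signs, so
\[
2\int\chi O\,\mathsf D\kappa\,\dr\psi=
\E_\m\Big[\chi\sum_{\substack{x\in\CC_o,\ y\in\Lambda\setminus\CC_o\\
x\sim y,\ \phi_y\ne0}}\Phi_{xy}\,\one_{\{\CC_o\cup\CC_y=S\}}\Big].
\]
Multiply \eqref{parts} by $\e^{s|S|}$, sum over $S$, and move the fluxes with
$\phi_y\ne0$ from the left side to the right. This gives \eqref{identity}. The
last claim is the case $\chi=1$, $s=0$.\qed

\begin{prop}\label{absorb}
There are $s_1>0$ and $c_5<\infty$ such that, for all $\m$, $o$, $\chi$ and
$s\in[0,s_1]$,
\[
\E_\m\big[\chi\,|\CC_o|\,\e^{s|\CC_o|}\big]\le
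c_5\,\E_\m\big[\chi\,\Phi\,\e^{s|\CC_o|}\big]+c_5\,(\E_\m\chi^2)^{1/2}.
\]
\end{prop}

\noindent{\it Proof:}\ \
Fix $S\ni o$, and a site $x\in S\setminus\{o\}$ with a neighbour outside $S$.
Let $\Phi^x$ be the part of $\Phi$ coming from the edges at $x$. We claim that
\begin{equation}\label{one}
\E_\m[\chi;\,\CC_o=S]\le C\,\E_\m[\chi\,\Phi^x;\,\CC_o=S].
\end{equation}
Given $\Gamma_o$, all neighbours of $x$ in $\Lambda\setminus S$ are dry with
probability at least $p^{2d}$, by \eqref{p}. So it suffices to prove
\eqref{one} with this event added on both sides.

Condition further on the absolute values of all heights other than $\phi_x$.
Then $a=|\phi_x|$ has density proportional to $\kappa(a)\e^{-U(a)}$, and
$\Phi^x=U'(a)$. Here $\kappa$ is as in the previous proof, and $U$ is the total
potential of the edges from $x$ to $S^c$. Thus $U$ is convex, $U(0)=0$ and
$U\ge V$. For $0\le a'\le a$ and $a''\ge0$ we have
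$V(a-a'')\le V(a)+V(a'-a'')$. Since the probabilities \eqref{open} are
nondecreasing, it follows that
\[
\kappa(a')\le\e^{2dV(a)}\kappa(a),\qquad a'\le a .
\]
Define $a_1,a_2$ by $U(a_1)=1$ and $U(a_2)=2$. Then $a_1\le C$, and $V\le2$ on
$[0,a_2]$. For $a'\le a_1$ this yields
\[
(\e^{-1}-\e^{-2})\,\kappa(a')\le\e^{4d}\int_{a_1}^{a_2}\kappa\,U'\e^{-U}\dr a .
\]
On $[a_1,\infty)$ we have $U'\ge1/a_1$. Together these give
$\int\kappa\,\e^{-U}\le C\int\kappa\,U'\e^{-U}$, which proves \eqref{one}.

There are at least $|\partial S|/(2d)-1$ choices of $x$. This is at least
$c_4|S|/(4d)$ when $|\partial S|>c_4|S|$ and $|S|\ge4d/c_4$. Multiplying
\eqref{one} by $\e^{s|S|}$ and summing over $x$ and over such $S$ produces the
first term of the bound. By the Cauchy--Schwarz inequality and
Proposition~\ref{boundary}, the other sets contribute at most
$C(\E_\m\chi^2)^{1/2}$ if $s_1$ is small.\qed

\vskip 0.1in
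We combine the last two propositions in a continuity argument. Fix $n_0$, and
let
\[
\zeta(s)=\sup\ \E_\m\big[V'(|\phi_y|+h_e)\,(\e^{s|\CC_y|}-1)\big].
\]
The supremum is over all models with $|\Lambda|\le n_0$ and all their boundary
edges $e$, and $y$ is the end of $e$ in $\Lambda$. Clearly $\zeta(0)=0$. By
Proposition~\ref{ward} with $o=y$,
\begin{equation}\label{edgeflux}
\E_\m\big[V'(|\phi_y|+h_e);\,\phi_y\ne0\big]\le2\e^{-J}.
\end{equation}
Since $|\CC_y|\le n_0$, the function $\zeta$ is therefore locally Lipschitz.
Put $\zeta_0=1/(4dc_5)$. We shall find $s_0\in(0,s_1]$, independent of $n_0$,
such that
\begin{equation}\label{boot}
s\le s_0\ \text{ and }\ \zeta(s)\le\zeta_0\qquad\Longrightarrow\qquad
\zeta(s)\le\zeta_0/2 .
\end{equation}

Suppose that $s\le s_1$ and $\zeta(s)\le\zeta_0$, and let $|\Lambda|\le n_0$.
Given $\Gamma_o=\gamma$, each edge $xy$ in the last term of \eqref{identity} is
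a boundary edge of $\m^\gamma$, with $h_{xy}=|\phi_x|$. That term is thus at
most $2d\zeta_0\,\E_\m[\chi|\CC_o|\e^{s|\CC_o|}]$. Bounding it by
Proposition~\ref{absorb} and rearranging, we obtain
\begin{equation}\label{closed}
\E_\m\big[\chi\,\Phi\,\e^{s|\CC_o|}\big]\le
2\|\chi'\|_\infty\E_\m\e^{s|\CC_o|}+C\chi(0)+(\E_\m\chi^2)^{1/2}.
\end{equation}
The choice $\chi=1$, together with Proposition~\ref{absorb}, gives
\begin{equation}\label{small}
\E_\m\big[\e^{s|\CC_o|}-1\big]\le s\,\E_\m\big[|\CC_o|\e^{s|\CC_o|}\big]\le Cs .
\end{equation}

Now take $\m,e,y$ as in the definition of $\zeta$, and let $H\ge1$. Apply
\eqref{closed} with $o=y$ and $\chi(a)=\min\{a/H,1\}$. By \eqref{dist},
$\E_\m\chi^2\le C/H^2$. So the event $\{|\phi_y|>H\}$ contributes at most $C/H$
to the expectation defining $\zeta(s)$.

For the complementary event consider
\[
g(a)=\E_\m\big[\e^{s|\CC_y|}-1\ \big|\ \phi_y=a\big],\qquad a>0 .
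\]
The conditional law of the field increases stochastically with $a$. The
probability that an edge is open with both ends positive is a nondecreasing
function of the field. Hence $g$ is nondecreasing. By symmetry and
\eqref{edgeflux}, the event $\{|\phi_y|\le H\}$ contributes at most
$2\e^{-J}g(H)$.

The function $g$ does not depend on the values of $h$ on the edges at $y$. Let
$\m'$ be the model in which these values are replaced by $0$. By \eqref{dist},
with $\P_{\m'}$-probability at least $1/2$ all neighbours of $y$ have heights
in $[-C,C]$. Given such heights, $\phi_y\ge H$ with probability at least
$\e^{-2dV(H+1+C)}/(\e^J+\int\e^{-V})$. Applying \eqref{small} to $\m'$, we get
\[
g(H)\le\frac{\E_{\m'}[\e^{s|\CC_y|}-1]}{\P_{\m'}(\phi_y\ge H)}\le C(H)\,s .
\]
Thus $\zeta(s)\le C/H+C(H)s$. Choosing first $H$ large and then $s_0$ small
proves \eqref{boot}. By continuity $\zeta\le\zeta_0$ on $[0,s_0]$. As $n_0$ was
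arbitrary, \eqref{small} shows that
\begin{equation}\label{volume}
\E_\m\e^{s_0|\CC_o|}\le C\qquad\text{for all }\m\text{ and }o .
\end{equation}

It remains to pass from the volume to the load. Choose $\delta_0\in(0,1/2]$
with $2\delta_0a\le1+V(a)/2$ for all $a\ge0$. In \eqref{wm} we have
$Z(\m^\gamma)\le Z(\m\setminus S)\le\e^{-J|S|}Z(\m)$. Each edge $e=xy$ meeting
$S$ has weight at most $\e^{-V(\Delta_e)}$, and
$\Delta_e\ge|\psi_x-\psi_y|$. Therefore
\[
\e^{\delta_0\|\gamma\|}w_\m(\gamma)\le C^{|S|}\prod_{x\in S}
\big(1+\psi_x^{-1/2}\big)\,\e^{-V(\psi_x-\psi_{x-\be_1})/2}.
\]
Integrate the heights in decreasing order of the first coordinate. Each
integral is bounded by a constant. There are at most $C^n$ connected graphs
$(S,\omega)$ with $n$ sites containing $o$, so
$\E_\m[\e^{\delta_0\|\Gamma_o\|};\,|\CC_o|=n]\le C^n$. Consequently
\[
\P_\m(\|\Gamma_o\|>c_6n)\le\P_\m(|\CC_o|>n)+\e^{-\delta_0c_6n}\sum_{j\le n}C^j .
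\]
For large $c_6$ the right side is exponentially small in $n$, by
\eqref{volume}. This proves Theorem~\ref{Key}.\qed

\end{document}
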